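\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\newcommand{\dd}{{\rm d}}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Ww}{\mathcal W}
\newcommand{\Yy}{\mathcal Y}
\newcommand{\e}{\varepsilon}

\title{Logarithmic corrections to diffusion for a single Keller-Segel cell in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a planar Brownian cell that is attracted or repelled by a diffusing chemical of its own production. Whether such a cell traps itself, diffuses normally or diffuses anomalously has been debated in the physics literature since the work of Tsori and de Gennes. We answer this question for any fixed coupling below a universal threshold. The mean square displacement is asymptotic to a constant times $t(\log t)^{-2}$ in the attractive case and to a constant times $t(\log t)^{2/3}$ in the repulsive case, and the rescaled path converges to a Brownian motion. We treat the self-interaction term, which the particle system of Fournier and Toma\v sevi\'c leaves out: each dyadic scale of the memory is shown to act, to leading order, as an instantaneous friction.
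\end{abstract}

\section{Introduction and main results}\label{intro}

We are interested in the long time behavior of one cell that moves in the plane and responds to a chemical it secretes. The position $Z_t$ of the cell and the concentration $c_t$ solve
\begin{equation}\label{model}
\begin{cases}
\dd Z_t=\sqrt2\,\dd W_t+\chi\nabla c_t(Z_t)\dd t, & Z_0=0,\\[3pt]
\theta\partial_tc_t(z)=\Delta c_t(z)+\theta K_\kappa(z-Z_t), & c_0=0,
\end{cases}
\qquad\hbox{where}\quad K_t(z):=\frac1{4\pi t}e^{-\frac{\theta|z|^2}{4t}}
\end{equation}
and where $W$ is a planar Brownian motion. The sensitivity $\chi\neq0$ is positive for an attractant and negative for a repellent. The number $\theta>0$ is the diffusivity of the cell divided by that of the chemical. The source $\theta K_\kappa$ is a Gaussian probability density, so that $\kappa>0$ measures the size of the cell. The chemical is not degraded. Solving the second equation, we get
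\begin{equation}\label{sde}
Z_t=\sqrt2\,W_t+\chi\int_0^t\int_0^s\nabla K_{\kappa+s-r}(Z_s-Z_r)\dd r\dd s.
\end{equation}
This equation has a unique strong solution, since its kernel is bounded and Lipschitz continuous.

\medskip

The plane is critical for this model. Indeed, $(Z_{Tt}/\sqrt T)_{t\geq0}$ solves \eqref{sde} with the same $\chi$ and $\theta$, and with $\kappa/T$ in place of $\kappa$. Thus the interaction does not weaken at large scales, and all the dyadic ranges of the age $s-r$ count equally. However small $\chi$ is, their cumulative effect is not a small perturbation once $\log t$ is much larger than $1/|\chi|$.

\medskip

Several answers have been proposed, none of them rigorous. Tsori-de Gennes \cite{TdG} argued that the cell becomes trapped in its own cloud of attractant when the coupling exceeds a critical value. Grima \cite{G}, working with a degrading chemical, found that self-localization is impossible, and that a strong enough repulsion makes the motion ballistic. Sengupta-van Teeffelen-L\"owen \cite{STL} simulated the model without degradation (with another short time cutoff) and reported normal diffusion at large times for both signs. More recently, Romano-Gambassi \cite{RG} predicted a logarithmic aging of the diffusivity in the plane, with a mean square displacement of order $t(\log t)^{-2}$ for an attractant and superdiffusion for a repellent. Our main result confirms this last picture.

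\begin{theorem}\label{main}
There are universal constants $\chi_*>0$ and $C>0$ with the following property. Let $\theta>0$, $\kappa>0$ and $0<|\chi|\sqrt\theta\leq\chi_*$. There is $\varrho=\varrho(\chi,\theta)\in[\frac12,1]$, with $1-\varrho\leq C(|\chi|\sqrt\theta)^{1/5}$, such that (i) and (ii) below hold with
$$
\sigma(t):=\frac{8\pi}{\varrho\,\chi\,\theta\log t}\quad\hbox{if }\chi>0,\qquad\qquad
\sigma(t):=\Big(\frac{3\varrho\,|\chi|\log t}{8\pi\theta}\Big)^{1/3}\quad\hbox{if }\chi<0.
$$

(i) As $t\to\infty$, we have $\E[|Z_t|^2]\sim4t\,\sigma(t)^2$.

\medskip

(ii) As $T\to\infty$, the process $(Z_{Tt}/(\sigma(T)\sqrt{2T}))_{t\geq0}$ converges in law, in $C([0,\infty),\R^2)$, to a standard Brownian motion.
\end{theorem}

The number $\varrho$ is the limiting correlation coefficient between $Z_t$ and $W_t$. By scaling, the theorem also describes what happens to a point cell.

\begin{cor}\label{point}
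Fix $\chi$ and $\theta$ as in Theorem~\ref{main} and write $Z^\kappa$ for the solution to \eqref{sde}. As $\kappa\to0$, the process $Z^\kappa/(\sqrt2\,\sigma(1/\kappa))$ converges in law to a standard Brownian motion. In particular, for each $t>0$, $|Z^\kappa_t|$ tends in probability to $0$ if $\chi>0$ and to $\infty$ if $\chi<0$.
\end{cor}

We can also follow the crossover from free diffusion to these two regimes.

\begin{theorem}\label{cross}
Fix $\theta>0$, $\kappa>0$ and $\mu\in\R$. If $\chi\to0$ and $T\to\infty$ with $\chi\log T\to\mu$, then $(Z_{Tt}/\sqrt{2T})_{t\geq0}$ converges in law to $\sigma_\mu$ times a standard Brownian motion, where $\sigma_\mu\in(0,\infty)$ is determined by
$$
\int_{\sigma_\mu}^1\frac{(1+\theta y^2)^2}{y^2}\dd y=\frac{\theta\mu}{8\pi}.
$$
\end{theorem}

\paragraph{About the threshold.} In our units, the argument for trapping is that a static source creates the field $c\simeq-\frac1{2\pi}\log|z|$, and that $e^{\chi c}$ is integrable at infinity when $\chi>4\pi$. Theorem~\ref{main} covers every value of $\chi$ provided $\theta\leq(\chi_*/\chi)^2$, that is, provided the chemical is fast enough. In that range nothing happens at $4\pi$: for every $\chi>0$ the diffusivity tends to zero, and yet $|Z_t|\to\infty$ in probability. We do not compute $\chi_*$, and we prove nothing when $|\chi|\sqrt\theta$ is large.

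\paragraph{References.} We know of no earlier rigorous result on the long time behavior of \eqref{model}. The closest mathematical work is that of Fournier-Toma\v sevi\'c \cite{FT}, who derive the doubly parabolic Keller-Segel equation from a system of $N$ point cells. There, each cell feels the chemical of the others but not its own. Corollary~\ref{point} shows, for one cell, that the omitted term has no nondegenerate meaning at $\kappa=0$.

\medskip

When the chemical does not diffuse, one obtains the self-interacting diffusions of Durrett-Rogers \cite{DR} and Cranston-Le Jan \cite{CL}. For the planar self-repelling one, T\'oth-Valk\'o \cite{TV} proved superdiffusive bounds, and Cannizzaro-Giles \cite{CG} proved an invariance principle in a weak coupling limit analogous to that of Theorem~\ref{cross}. Sharp logarithmic corrections at fixed coupling are known for some other critical models, see Armstrong-Bou-Rabee-Kuusi \cite{ABK} and Cannizzaro-Moulard-Toninelli \cite{CMT}. The works \cite{TV,CG,ABK,CMT} start from a stationary environment or an explicit invariant measure. We have neither for \eqref{model}.

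\paragraph{Strategy.} We set $g_t(x):=(2\pi t)^{-1}e^{-|x|^2/(2t)}$, $\e:=\chi\sqrt\theta/4$ and $X:=\sqrt{\theta/2}\,Z$, so that \eqref{sde} becomes
\begin{equation}\label{X}
X_t=\sqrt\theta\Big(W_t+\int_0^tb_s(X)\dd s\Big),\qquad b_t(x):=\e\int_0^t\nabla g_{\kappa+t-r}(x_t-x_r)\dd r.
\end{equation}
We follow the running diffusivity and the running correlation
$$
D(t):=\frac{\E[|X_t|^2]}{2t},\qquad \rho(t):=\frac{\E[X_t\cdot W_t]}{2t\sqrt{D(t)}}\in[-1,1],
$$
and compute how they change when $t$ is doubled. By scaling, it suffices to go from $t=1$ to $t=2$, uniformly in $\kappa$.

\medskip

The idea of \cite{FT} is to freeze the emission time $r$, apply the It\^o formula in the current time only, and then integrate in $r$. This turns an interaction with the past into an instantaneous one. In \cite{FT} the outcome is a bound by the Coulomb interaction between two cells, which is infinite when the two cells are the same. Our Gaussian computation on one scale can be written in a similar form, as an identity. If $X$ were $\sqrt D$ times a Brownian motion $\bar X$, it would give, see \eqref{ito},
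$$
\e\int_1^2\int_0^1\nabla g_{\kappa+t-r}(X_t-X_r)\dd r\dd t=-\int_0^2\Xi_v\dd\bar X_v,\qquad\int_0^2\E[\Xi_v]\dd v\simeq\frac{\log2}\pi\,\frac{\e\sqrt D}{(1+D)^2}\,I_2,
$$
for some adapted matrix process $\Xi$ and for small $\kappa$. So the first half of the path acts on the second half as a friction. We will see that the response of $X/\sqrt D$ to a slowly varying force is $\rho$ times this force. This leads to
\begin{equation}\label{ode}
\frac{\dd\log D}{\dd\log t}\simeq-\frac{\e\rho\sqrt D}{\pi(1+D)^2},\qquad\frac{\dd\rho}{\dd\log t}\simeq0.
\end{equation}
The exponents $-2$ and $2/3$ correspond to the two ends $D\to0$ and $D\to\infty$ of this equation.

\medskip

To prove \eqref{ode}, we need errors that are summable over all scales. They will be expressed in terms of $\delta=|\e|\sqrt D/(1+D)$, which tends to $0$ at both ends. The force exerted by $[0,1]$ during $[1+\tau,2]$ is removed by a Girsanov transform and expanded to first order. During $[1,1+\tau]$ this force is not small in terms of $\delta$, and we need to know that its effect is forgotten.

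\paragraph{Key coupling lemma.} We call \textit{admissible} any progressively measurable functional $f$ on the path space such that $|f_t|\leq\frac15|\e|(\kappa+t)^{-1/2}$. We denote by $\P^f$ the law of the solution to \eqref{X} with $b+f$ in place of $b$. It is well defined because this drift is bounded.

\begin{lemma}\label{coupling}
Assume that $|\e|$ is smaller than some universal constant. Let $f$ be admissible and vanish after time $\tau>0$. One can build $X$ with law $\P^f$, $X'$ with law $\P^0$ and a random time $\zeta\geq\tau$ such that $X-X'$ is constant on $[\zeta,\infty)$ and $\E[\sqrt\zeta]\leq2\sqrt\tau$.
\end{lemma}

The proof uses maximal couplings on blocks of growing length, a device that we borrow from the theory of $g$-measures, see Johansson-\"Oberg-Pollicott \cite{JOP} and Berger-Conache-Johansson-\"Oberg \cite{BCJO}.

\paragraph{Plan of the paper.} Section~\ref{sec:apriori} contains moment and small ball estimates. Section~\ref{sec:main} establishes the rigorous form of \eqref{ode}, namely Proposition~\ref{rec}. Theorems~\ref{main} and~\ref{cross} are deduced in Section~\ref{sec:conv}, and Lemma~\ref{coupling} is proved in Appendix~\ref{app}.

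\section{A priori estimates}\label{sec:apriori}

From now on, $|\e|$ is smaller than a universal constant. The letters $C$ and $c$ denote positive constants that do not depend on $\e$, $\theta$ or $\kappa$. We write $\|\cdot\|_p$ for the $L^p(\Omega)$-norm, $X^*_t:=\sup_{s\leq t}|X_s|$ and $\ell_t:=\sqrt{tD(t)}$. The processes $X$ and $W$ in \eqref{X} generate the same filtration $(\Ff_t)_{t\geq0}$. Their joint law is invariant when one orthogonal map is applied to both. In particular, their odd moments vanish, and $\E[X_t\otimes X_t]$ and $\E[X_t\otimes W_t]$ are multiples of $I_2$.

\medskip

Let $f$ be admissible and let $S$ be a stopping time. Under $\P^f$ and given $\Ff_S$, the process $(X_{S+t}-X_S)_{t\geq0}$ has the law $\P^{f'}$, where
$$
f'_t=f_{S+t}+\e\int_0^S\nabla g_{\kappa+S+t-r}(X_{S+t}-X_r)\dd r.
$$
Since $|\nabla g_u|\leq\frac1{10}u^{-3/2}$, the last term is bounded by $\frac15|\e|[(\kappa+t)^{-1/2}-(\kappa+S+t)^{-1/2}]$, so that $f'$ is again admissible. We call this the \textit{restart property}.

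\medskip

For $0<\tau\leq t$, let $L:=\exp(-\int_\tau^tf_s\cdot\dd W_s-\frac12\int_\tau^t|f_s|^2\dd s)$, where $W$ is the driving Brownian motion under $\P^f$. On $\Ff_t$, the measure $L\cdot\P^f$ equals $\P^{f{\bf1}_{[0,\tau]}}$, to which Lemma~\ref{coupling} applies. As $\int_\tau^t|f_s|^2\dd s\leq\e^2\log(t/\tau)$, we have, for $p\geq1$,
\begin{equation}\label{girs}
\|L\|_p\leq(t/\tau)^{p\e^2}\qquad\hbox{and}\qquad\|L-1\|_2^2\leq(t/\tau)^{\e^2}-1.
\end{equation}

We will twice use the following elementary form of the Hyers-Ulam theorem.

\begin{remark}\label{hyers}
If $V:[0,t]\to\R$ is bounded and $|V(s+s')-V(s)-V(s')|\leq a$ whenever $s+s'\leq t$, then $|V(s)-\frac stV(t)|\leq3a$ for all $s\in[0,t]$.
\end{remark}

\begin{proof}
We may assume that $V(t)=0$. Let $m=\sup_{[0,t/2]}|V|$. Comparing $s$ with $t-s$, we get $|V|\leq m+a$ on $[0,t]$. Comparing $s$ with $2s$, we get $2m\leq m+2a$.
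\end{proof}

\begin{proposition}\label{apriori}
For all $t>0$ and all admissible $f$, the following bounds hold.

\medskip

(i) For $s\in[t/2,t]$, we have $|\log(D(s)/D(t))|\leq\sqrt{|\e|}$.

\medskip

(ii) For $p\geq1$, we have $\E^f[(X_t^*)^p]^{1/p}\leq C_p\ell_t$.

\medskip

(iii) If $|\nabla\Phi(x)|\leq1+|x|$, then $|\E^f[\Phi(X_t/\ell_t)]-\E[\Phi(X_t/\ell_t)]|\leq C|\e|^{3/4}$.
\end{proposition}

\begin{proof}
The drift being bounded, $D$ is positive and continuous, and $D(0+)=\theta$. Hence (i) holds for small $t$. We assume (i) for all $t\leq T$. We show that (ii) and (iii) hold for $t\leq T$, as well as (i) with $\frac12\sqrt{|\e|}$ on the right. By continuity, this proves the statement. Our assumption implies that
\begin{equation}\label{quarter}
\ell_s\leq2(s/t)^{1/4}\ell_t\qquad\hbox{for } s\leq t\leq T.
\end{equation}

{\it Step 1.} Let $R(t):=\sup_f\E^f[X^*_t]$. The drift being bounded, $\Gamma:=\sup_{t\leq T}R(t)/\ell_t$ is finite. Restarting each time the path has moved by $2R(t)$ and using the Markov inequality, we get $\P^f(X_t^*\geq2kR(t))\leq2^{-k}$. Thus $\|X_t^*\|_p\leq C_pR(t)$ under any $\P^f$.

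\medskip

{\it Step 2.} Fix $n\geq2$ and $\tau=t/n^2$, and apply Lemma~\ref{coupling} to $f{\bf1}_{[0,\tau]}$. We have $(X-X')^*_t\leq X^*_{\zeta\wedge t}+(X')^*_{\zeta\wedge t}$ and $\P(\zeta>t/n)\leq2n^{-1/2}$. By Step 1,
\begin{equation}\label{dist}
\|(X-X')^*_t\|_2\leq CR(t/n)+Cn^{-1/8}R(t).
\end{equation}
Writing $\E^f[X_t^*]=\E^f[LX_t^*]+\E^f[(1-L)X^*_t]$ and using \eqref{girs}, we find
$$
R(t)\leq\E[X^*_t]+CR(t/n)+C\omega_nR(t),\qquad\hbox{where}\quad\omega_n:=n^{-1/8}+(n^{2\e^2}-1)^{1/2}.
$$
Next we cut $[0,t]$ into $n$ equal pieces and bound the largest of the $n$ oscillations through their eighth moments. This gives
$$
\E[X^*_t]\leq\sum_{i<n}\E[|X_{it/n}|]+Cn^{1/8}R(t/n)\leq Cn\ell_t+Cn^{1/8}R(t/n).
$$
By \eqref{quarter}, $R(t/n)\leq2\Gamma n^{-1/4}\ell_t$. Consequently $\Gamma\leq Cn+C\omega_n\Gamma$. Choosing $n$ large and then $\e$ small, we obtain $\Gamma\leq C$, whence (ii).

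\medskip

{\it Step 3.} For (iii), we may assume that $\Phi(0)=0$. By (ii), \eqref{girs} and \eqref{dist}, the difference is at most $C\omega_n$. It remains to take $n=\lceil|\e|^{-8}\rceil$.

\medskip

{\it Step 4.} Let $V(s):=sD(s)$ and $s+s'\leq t\leq T$. We restart at time $s$ and apply (iii) to the coordinates and to $|x|^2/2$. With \eqref{quarter}, this gives $|V(s+s')-V(s)-V(s')|\leq C|\e|^{3/4}V(t)$. By Remark~\ref{hyers}, $|\log(D(s)/D(t))|\leq C|\e|^{3/4}\leq\frac12\sqrt{|\e|}$ for $s\in[t/2,t]$.
\end{proof}

When $D$ is large, the cell feels the chemical of age $u$ only if it is within distance $\sqrt u\ll\ell_u$ of the place of emission. We thus need a small ball estimate. We set $\psi(x):=(1+|x|)^{-3}$.

\begin{lemma}\label{small}
Let $\eta\in(0,1)$. If $|\e|$ is smaller than some constant depending only on $\eta$, then for all $t>0$, $a>0$, $z\in\R^2$ and all admissible $f$,
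$$
\E^f\big[\psi\big((z+X_t)/a\big)\big]\leq C_\eta(a/\ell_t)^{2-\eta}.
$$
\end{lemma}

\begin{proof}
{\it Step 1.} As $\e\to0$, the law of $U:=X_t/\ell_t$ under $\P^f$ tends to the standard Gaussian law, uniformly in $t,f,\theta,\kappa$. Indeed, fix $n$ and restart at the times $it/n$. By Proposition~\ref{apriori}-(iii), the characteristic function of $X_t/\ell_{t/n}$ at $\xi$ differs by at most $Cn|\xi||\e|^{3/4}$ from that of a sum of $n$ i.i.d. centered variables with covariance $I_2$ and bounded third moments. By (i), $\ell_t/\ell_{t/n}\to\sqrt n$. We let $\e\to0$ and then $n\to\infty$.

\medskip

{\it Step 2.} We claim that there is a universal $C_0$ such that, for each $\Lambda\geq2$ and all $\e$ small enough depending on $\Lambda$,
\begin{equation}\label{onestep}
\E^f\big[\psi\big((z+X_t)/\ell_{t/\Lambda}\big)\big]\leq C_0\Lambda^{-1}\psi(z/\ell_t).
\end{equation}
We may assume that $\ell_t/\ell_{t/\Lambda}\in[\frac12\sqrt\Lambda,2\sqrt\Lambda]$ for all $t$. It thus suffices to bound $\E^f[\psi(\sqrt\Lambda(y+U))]$ by $C\Lambda^{-1}\psi(y)$ for $y\in\R^2$. Such a bound holds for a standard Gaussian $U$: use that $\psi$ is integrable and, when $|y|\geq1$, distinguish whether $|U|\leq|y|/2$ or not. By Step 1, it also holds under $\P^f$ for $|y|\leq\Lambda$. For $|y|>\Lambda$, the expectation is at most
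$$
\psi(\sqrt\Lambda y/2)+\P^f(|U|\geq|y|/2)\leq C\Lambda^{-3/2}|y|^{-3}+C|y|^{-4}\leq C\Lambda^{-1}\psi(y).
$$

{\it Step 3.} Fix $\Lambda$ so large that $C_0/\Lambda\leq(2\sqrt\Lambda)^{\eta-2}$. We may assume that $a/\ell_t\leq(2\sqrt\Lambda)^{-1}$. Let $n\geq0$ be the largest integer such that $a/\ell_t\leq(2\sqrt\Lambda)^{-n-1}$, and let $t_k:=t\Lambda^{-k}$. Then $a\leq\ell_{t_{n+1}}$. We cut $[0,t]$ into a first interval, followed by intervals of lengths $t_1,\dots,t_n$. Applying \eqref{onestep} on these $n$ intervals, starting from the last one, we get
$$
\E^f\big[\psi\big((z+X_t)/a\big)\big]\leq\E^f\big[\psi\big((z+X_t)/\ell_{t_{n+1}}\big)\big]\leq(C_0/\Lambda)^n\leq C_\eta(a/\ell_t)^{2-\eta}.\qedhere
$$
\end{proof}

\section{Main computation}\label{sec:main}

In this section all times lie in $[0,2]$. We write $D=D(1)$ and $\rho=\rho(1)$, and we introduce
$$
\delta:=\frac{|\e|\sqrt D}{1+D},\qquad\alpha:=\frac\delta{\sqrt{1+D}},\qquad\beta:=\frac\delta{1+D}.
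$$
The memory force will be of size $\alpha$ and its average effect of size $\beta$. Note that
\begin{equation}\label{rel}
\delta\leq|\e|,\qquad\max\{1+D,1/D\}\leq\delta^{-2},\qquad\delta^3\leq\beta\leq\alpha\leq\delta,\qquad\alpha^2=\beta\delta,\qquad\alpha\delta\leq\beta.
\end{equation}
Our aim is the following result, in which the implied constants are universal.

\begin{proposition}\label{rec}
If $|\e|$ is smaller than some universal constant, then for all $\theta>0$ and $\kappa>0$,
$$
\frac{D(2)}{D(1)}=1-\rho\gamma+O(\beta\delta^{1/5})\qquad\hbox{and}\qquad\rho(2)=\rho(1)+O(\beta\delta^{1/5}),
$$
where
$$
\gamma:=\frac{\e\sqrt D}{2\pi}\int_1^2\int_0^1\frac{t-r}{(\kappa+(1+D)(t-r))^2}\dd r\dd t.
$$
\end{proposition}

Below, $p\geq2$ and $N\geq1$ are arbitrary fixed exponents. We write $A\preceq B$ if for every $\eta>0$ there are $C$ and $\e_0>0$, depending only on $\eta,p,N$, such that $A\leq C\delta^{-\eta}B$ whenever $|\e|\leq\e_0$. For instance, $\log(1/\delta)\preceq1$. We denote by $O_*(B)$ a random variable whose $L^p$-norm is $\preceq B$ for every $p$. Proposition~\ref{rec} uses finitely many choices of $(\eta,p,N)$, so the final condition on $\e$ is universal.

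\medskip

Points of $\R^4$ are written $y=(y^x,y^w)$, and $\nabla_x,\nabla_w$ are the corresponding gradients. We set
$$
Y_t:=\Big(\frac{X_t}{\sqrt D},W_t\Big),\qquad Y_{s,t}:=Y_t-Y_s,\qquad\Sigma:=\E[Y_1\otimes Y_1]=\begin{pmatrix}I_2&\rho I_2\\\rho I_2&I_2\end{pmatrix}.
$$
By Proposition~\ref{apriori}-(i), both $D(h)/D$ and $D/D(h)$ are $\preceq1$ for $h\in[\delta^N,2]$. The restart property and Proposition~\ref{apriori}-(ii) thus give
\begin{equation}\label{mom}
\Big\|\sup_{v\in[s,t]}|Y_{s,v}|\Big\|_p\leq C_p(t-s)^{1/4},\qquad\hbox{and}\quad\Big\|\sup_{v\in[s,t]}|Y_{s,v}|\Big\|_p\preceq(t-s)^{1/2}\quad\hbox{if }t-s\geq\delta^N.
\end{equation}
Similarly, if $t-s$ and $u$ belong to $[\delta^N,2]$ and if $z$ is $\Ff_s$-measurable, Lemma~\ref{small} gives the almost sure bound
\begin{equation}\label{ball}
\E\big[\psi\big((z+X_t)/\sqrt u\big)\,\big|\,\Ff_s\big]\preceq\frac u{D(t-s)}.
\end{equation}
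We also use the following elementary bounds. The bound of $\nabla g$ by $u^{-3/2}\psi(x/\sqrt u)$ is, up to constants, the one employed in \cite{FT}.
\begin{equation}\label{kernel}
\begin{gathered}
|\nabla g_{\kappa+u}(x)|+u|\partial_u\nabla g_{\kappa+u}(x)|\leq C\min\big\{|x|u^{-2},\,u^{-3/2}\psi(x/\sqrt u)\big\},\\
|\nabla^2g_{\kappa+u}(x)|\leq Cu^{-2}\psi(x/\sqrt u).
\end{gathered}
\end{equation}

We first estimate the force exerted at time $t\geq s$ by the chemical emitted before time $s$,
$$
f^s_t:=\e\int_0^s\nabla g_{\kappa+t-r}(X_t-X_r)\dd r.
$$
We always have $|f^s_t|\leq(t-s)^{-1/2}$.

\begin{lemma}\label{force}
If $t-s\geq\delta^N$, then $\|f^s_t\|_p\preceq\alpha(t-s)^{-1/2}$. If moreover $\delta^N\leq t'-t\leq t-s$, then
$$
\|f^s_{t'}-f^s_t\|_p\preceq\frac{\delta\sqrt{t'-t}}{t-s}.
$$
\end{lemma}

\begin{proof}
Assume first that $D\leq1$, so that $\alpha$ and $\delta$ are of order $|\e|\sqrt D$. By \eqref{kernel},
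$$
|f^s_t|\leq C|\e|\int_0^s\frac{|X_t-X_r|}{(t-r)^2}\dd r,\qquad
|f^s_{t'}-f^s_t|\leq C|\e|\int_0^s\Big[\frac{(t'-t)|X_t-X_r|}{(t-r)^3}+\frac{|X_{t'}-X_t|}{(t-r)^2}\Big]\dd r,
$$
and both claims follow from \eqref{mom}.

\medskip

Assume now that $D>1$, so that $\alpha$ is of order $|\e|/D$ and $\delta$ of order $|\e|/\sqrt D$. For $u\in[\delta^N,2]$ and an interval $I\subset[0,2]$ of length at most $u$, let $\mathcal O(z):=\int_I\psi((z-X_r)/\sqrt u)\dd r$. We claim that
\begin{equation}\label{occ}
\Big\|\sup_{z\in\R^2}\mathcal O(z)\Big\|_p\preceq\frac uD.
\end{equation}
By \eqref{ball}, the conditional expectation given $\Ff_r$ of the part of $\mathcal O(z)$ after time $r$ is $\preceq\frac uD+\int_{u/D}^u\frac u{Dv}\dd v\preceq\frac uD$. Writing $\mathcal O(z)^q$ as an ordered integral, as in Khasminskii's lemma, we get $\|\mathcal O(z)\|_q\preceq u/D$ for every integer $q$. We have $\mathcal O(z')\leq8\,\mathcal O(z)$ when $|z-z'|\leq\sqrt u$. Hence the supremum over $|z|\leq\delta^{-2}$ reduces to a maximum over $C\delta^{-N-4}$ points, which costs only a factor $C\delta^{-(N+4)/q}$, with $q$ as large as we wish. The supremum over $|z|>\delta^{-2}$ is at most $Cu\delta^6+u{\bf1}_{\{X_2^*\geq\delta^{-2}/2\}}$, and the last event has probability at most $C_q\delta^q$ by \eqref{rel} and \eqref{mom}. This proves \eqref{occ}.

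\medskip

Let $U(v,z):=\e\int_0^s\nabla g_{\kappa+v-r}(z-X_r)\dd r$. We split $[0,s]$ into the sets $\{r:u\leq t-r<2u\}$, with $u=2^k(t-s)$ and $k\geq0$. By \eqref{kernel} and \eqref{occ},
$$
\Big\|\sup_{v\in[t,2t-s],\,z\in\R^2}\big(|U|+\sqrt{t-s}\,|\nabla U|+(t-s)|\partial_vU|\big)\Big\|_p\preceq\frac{|\e|}{D\sqrt{t-s}}.
$$
Since $f^s_v=U(v,X_v)$ and $X_{t'}-X_t=O_*(\sqrt{D(t'-t)})$, both claims follow.
\end{proof}

We next compare the increments after time $s$ with those of a cell that has no past.

\begin{lemma}\label{junction}
Let $h=t-s$ and $\tau\in[\delta^N,h]$, and set
$$
A:=\int_{s+\tau}^tf^s_v\dd v,\qquad M:=\int_{s+\tau}^tf^s_v\cdot\dd W_v,\qquad L:=\exp\Big(-M-\frac12\int_{s+\tau}^t|f^s_v|^2\dd v\Big).
$$
Then $A=O_*(\alpha\sqrt h)$, $M=O_*(\alpha)$ and $L=1-M+O_*(\alpha^2)$. Moreover, a.s., for all $\Lambda>0$ and all $\Phi$ such that $|\nabla\Phi(y)|\leq\Lambda(1+|y|)^2$,
\begin{equation}\label{junc}
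\Big|\E\big[L\,\Phi\big(Y_{s,t}+(0,A)\big)\,\big|\,\Ff_s\big]-\E[\Phi(Y_h)]\Big|\leq C\Lambda\tau^{1/16}.
\end{equation}
\end{lemma}

\begin{proof}
The bounds on $A$ and $M$ follow from Lemma~\ref{force} and the Burkholder-Davis-Gundy inequality. Let $L_v$ be defined as $L$, with $v$ in place of $t$. By \eqref{girs}, $L_v=O_*(1)$. The same inequality then shows that $L_v-1=-\int_{s+\tau}^vL_rf^s_r\cdot\dd W_r$ is $O_*(\alpha)$, and next that $L-1+M=-\int_{s+\tau}^t(L_v-1)f^s_v\cdot\dd W_v$ is $O_*(\alpha^2)$.

\medskip

For a path $x$, let $\Ww_v(x):=\theta^{-1/2}x_v-\int_0^vb_r(x)\dd r$ and $\Yy(x):=(x/\sqrt D,\Ww(x))$. Under any $\P^f$, we have $\|\Yy^*_v\|_p\leq C_pv^{1/4}$ for $v\leq2$. With $\tilde X:=X_{s+\cdot}-X_s$, we have $\Ww_h(\tilde X)=W_t-W_s+\int_s^tf^s_v\dd v$. Thus $Y_{s,t}+(0,A)$ differs from $\Yy_h(\tilde X)$ by at most $2\sqrt\tau$. Under $L\cdot\P(\,\cdot\,|\Ff_s)$, the law of $\tilde X$ on $[0,h]$ is $\P^f$ for some admissible $f$ vanishing after $\tau$. We couple it with $X'$ as in Lemma~\ref{coupling}. After time $\zeta$, the two drifts differ only through the paths on $[0,\zeta]$, so that
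$$
\int_\zeta^\infty|b_v(\tilde X)-b_v(X')|\dd v\leq\frac{|\e|}5\int_\zeta^\infty\int_0^\zeta(v-r)^{-3/2}\dd r\dd v\leq\sqrt\zeta.
$$
Hence $|\Yy_h(\tilde X)-\Yy_h(X')|\leq\Yy^*_{\zeta\wedge h}(\tilde X)+\Yy^*_{\zeta\wedge h}(X')+\sqrt{\zeta\wedge h}$. Since $\P(\zeta>\sqrt\tau)\leq2\tau^{1/4}$, the $L^2$-norm of this quantity is at most $C\tau^{1/8}+C\tau^{1/16}$, and \eqref{junc} follows.
\end{proof}

Each time we use \eqref{junc}, $1/h$ and the $L^p$-norms of $\Lambda$ will be bounded by a fixed power of $1/\delta$, and we take for $\tau$ a much higher power of $\delta$. The right hand side is then smaller than any prescribed power of $\delta$. We call such errors \textit{negligible}.

\medskip

Here are three consequences. First, for a monomial $\Phi$ of degree $k\in\{1,2,3\}$ and $h=t-s\geq\delta^N$,
\begin{equation}\label{J1}
\E[\Phi(Y_{s,t})|\Ff_s]=\E[\Phi(Y_h)]+O_*(\alpha h^{k/2}).
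\end{equation}
Second, define
$$
\Delta_p:=\sup\big\|\E[\Phi(Y_{s,t})|\Ff_s]-\E[\Phi(Y_{t-s})]\big\|_p,
$$
where the supremum is over $0\leq s\leq t\leq2$ and the monomials of degree $1$ or $2$. By \eqref{J1} if $t-s\geq\delta^{12}$, and by \eqref{mom} otherwise,
\begin{equation}\label{crude}
\Delta_p\preceq\alpha.
\end{equation}
Third, for $h\in[\delta^N,2]$,
\begin{equation}\label{J2}
\big|h^{-1}\E[Y_h\otimes Y_h]-\Sigma\big|\preceq\alpha.
\end{equation}
Indeed, let $V(s)$ be an entry of $\E[Y_s\otimes Y_s]$, let $t\in[\delta^N,2]$ and $s+s'\leq t$. Then $|V(s+s')-V(s)-V(s')|\preceq\alpha t$, by \eqref{J1} if $s'\geq\delta^{4N+12}$ and by \eqref{mom} otherwise. By Remark~\ref{hyers}, $|V(s)/s-V(t)/t|\preceq\alpha$ for $s\in[t/2,t]$, and $O(\log(1/\delta))$ such steps lead from $h$ to $1$.

\medskip

We now perform the Gaussian computation for a Brownian motion $\bar Y=(\bar X,\bar W)$ with covariance $\Sigma$. Since $\partial_tg=\frac12\Delta g$, the It\^o formula gives, for fixed $u>0$ and $z\in\R^2$,
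\begin{equation}\label{ito}
\nabla g_{\kappa+u}(z+\sqrt D\bar X_h)=\nabla g_{\kappa+u+Dh}(z)+\sqrt D\int_0^h\nabla^2g_{\kappa+u+D(h-v)}(z+\sqrt D\bar X_v)\dd\bar X_v.
\end{equation}
The integrand has the constant mean $\nabla^2g_{\kappa+u+Dh}(z)$. For $a_0\in\R$ and $a\in\R^4$, we set
$$
\Psi(y):=\e\,P(y)\,\nabla g_{\kappa+u}(z+\sqrt D\,y^x),\qquad\hbox{where}\quad P(y):=a_0+\frac{a\cdot y}{\sqrt h}.
$$
By \eqref{ito}, the mean of $\Psi(\bar Y_h)$ is
\begin{equation}\label{gauss}
\bar\Psi:=\e\,a_0\nabla g_{\kappa+u+Dh}(z)+\e\sqrt{Dh}\,\nabla^2g_{\kappa+u+Dh}(z)(a^x+\rho a^w).
\end{equation}
The next lemma transfers this formula to the true process. When $D$ is large, it is a local limit theorem.

\begin{lemma}\label{llt}
Let $\delta^N\leq h=t-s\leq u\leq2$ and $|a_0|,|a|\leq1$. Let $z$ be $\Ff_s$-measurable, with $z=0$ if $D\leq1$. Then
$$
\E[\Psi(Y_{s,t})|\Ff_s]=\bar\Psi+O_*(\beta\delta^{1/4}h^{-3/2}).
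$$
\end{lemma}

\begin{proof}
Let $n:=\lceil\delta^{-1/4}\rceil$ and $s_i:=s+ih/n$. Let $S_k$ be a sum of $k$ independent copies of $Y_{h/n}$, independent of everything else.

\medskip

{\it Step 1.} We replace $Y_{s,t}$ by $S_n$. Set $V_i:=Y_{s,s_i}+S_{n-i}$ and $T_i:=\E[\Psi(V_i)|\Ff_s]$. Let $L_i$ and $A_i$ be given by Lemma~\ref{junction} on $[s_{i-1},s_i]$. Up to a negligible error, $T_{i-1}=\E[L_i\Psi(V_i+(0,A_i))|\Ff_s]$. Thus, up to a negligible error,
$$
|T_i-T_{i-1}|\leq\E\Big[\Big(|L_i-1||P(V_i)|+\frac{L_i|A_i|}{\sqrt h}\Big)B_i\,\Big|\,\Ff_s\Big],\qquad B_i:=\big|\e\nabla g_{\kappa+u}(z+\sqrt D\,V_i^x)\big|.
$$
The factor in front of $B_i$ is $O_*(\alpha)$. If $D\leq1$, then $z=0$ and $B_i=O_*(\alpha h^{-3/2})$ by \eqref{kernel}. If $D>1$, then $B_i\leq C|\e|u^{-3/2}\psi_i$, where $\psi_i:=\psi((z+\sqrt D\,V_i^x)/\sqrt u)\leq1$. Applying \eqref{ball} on $[s_{i-1},s_i]$, we get, for $q>1$,
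$$
\E[\psi_i^q|\Ff_s]^{1/q}\preceq\Big(\frac{nu}{Dh}\Big)^{1/q}\leq\delta^{-2(1-1/q)}\frac{nu}{Dh}.
$$
We use the conditional H\"older inequality with $q$ arbitrarily close to $1$, and recall that $u\geq h$. In both cases, $T_i-T_{i-1}=O_*(n\alpha^2h^{-3/2})$. As $\alpha^2=\beta\delta$, we obtain $T_n-T_0=O_*(\beta\delta^{1/2}h^{-3/2})$.

\medskip

{\it Step 2.} For $\omega\in\R^2$, we estimate
$$
\Upsilon(\omega):=\E\big[P(S_n)e^{i\omega\cdot S^x_n/\sqrt h}\big]-\E\big[P(\bar Y_h)e^{i\omega\cdot\bar X_h/\sqrt h}\big].
$$
The variable $U:=\sqrt{n/h}\,Y_{h/n}$ is symmetric. By \eqref{J2} and Proposition~\ref{apriori}-(ii), it has covariance $\Sigma+O(\delta^{1/2})$ and bounded fourth moments. With $\phi:=\E[e^{i\omega\cdot U^x/\sqrt n}]$ and $\phi_1:=\sqrt n\,\E[(a\cdot U)e^{i\omega\cdot U^x/\sqrt n}]$, we have
$$
\Upsilon(\omega)=a_0\phi^n+\phi_1\phi^{n-1}-\big(a_0+i(a^x+\rho a^w)\cdot\omega\big)e^{-|\omega|^2/2}.
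$$
Since $\delta^{1/2}\leq C/n$, the Taylor formula gives
$$
\phi=1-\frac{|\omega|^2}{2n}+O\Big(\frac{|\omega|^2+|\omega|^4}{n^2}\Big),\qquad\phi_1=i(a^x+\rho a^w)\cdot\omega+O\Big(\frac{|\omega|+|\omega|^3}n\Big).
$$
Hence, for a small universal $c>0$, we have $|\Upsilon(\omega)|\leq Cn^{-1}|\omega|e^{-|\omega|^2/8}$ when $|\omega|\leq c\sqrt n$.

\medskip

Let now $c\sqrt n\leq|\omega|\leq\delta^{-2}$. Set $\xi:=\omega/\sqrt h$ and $\varphi(v):=\E[e^{i\xi\cdot X_v/\sqrt D}]$, so that $\phi=\varphi(h/n)$. Choose $v_0=2^{-k}h/n$, with $k\geq0$, such that $c\leq|\xi|\sqrt{v_0}\leq2c$. Then $v_0\geq c^2\delta^{N+4}$. The Taylor formula and \eqref{J2} give $|\varphi(v_0)|\leq1-c^2/4$, provided $c$ is small enough. By Lemma~\ref{junction}, $|\varphi(2v)-\varphi(v)^2|\leq C\delta^{1/2}$ for $v\in[v_0,1]$. For small $\e$, the bound $|\varphi(v)|\leq1-c^2/4$ is therefore preserved when $v$ is doubled. Thus $|\phi|\leq1-c^2/4$, and $\Upsilon(\omega)$ is exponentially small in $n$, hence negligible. Finally, $|\Upsilon|\leq C$ everywhere.

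\medskip

{\it Step 3.} We use the formula $\nabla g_v(x)=(2\pi)^{-2}\int i\xi e^{i\xi\cdot x-v|\xi|^2/2}\dd\xi$, with $\xi=\omega/\sqrt{Dh}$. Since $\kappa+u\geq h$,
$$
|T_0-\bar\Psi|\leq\frac{|\e|}{(Dh)^{3/2}}\int_{\R^2}|\omega||\Upsilon(\omega)|e^{-\frac{|\omega|^2}{2D}}\dd\omega.
$$
The region $|\omega|\geq c\sqrt n$ is negligible, by Step 2 and because $D\leq\delta^{-2}$. The other region contributes at most $C|\e|(Dh)^{-3/2}n^{-1}\min\{1,D^2\}\leq C\beta\delta^{1/4}h^{-3/2}$.
\end{proof}

It remains to compute the response of the cell to the force $f^s$. The answer takes the form of an It\^o formula: for quadratic test functions, everything happens as if the drift $\rho f^s$ were added to a process $X/\sqrt D$ with independent increments.

\begin{lemma}\label{dynkin}
Let $F$ be a polynomial on $\R^4$ of degree at most $2$, with coefficients bounded by $1$. For $0\leq s\leq t\leq2$,
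$$
\Big\|\E[F(Y_{s,t})|\Ff_s]-\E[F(Y_{t-s})]-\rho\int_s^t\E\big[\nabla_xF(Y_{s,v})\cdot f^s_v\,\big|\,\Ff_s\big]\dd v\Big\|_p\preceq\alpha^2+\delta\Delta_{4p}.
$$
\end{lemma}

\begin{proof}
If $t-s\leq\delta^{16}$, this follows from \eqref{mom}, since $\alpha^2\geq\delta^4$. Otherwise, we apply Lemma~\ref{junction} with $\tau=2^{-m}(t-s)$, where $m=O(\log(1/\delta))$ is such that $\tau$ is negligible. We write $f=f^s$.

\medskip

{\it Step 1.} Expanding \eqref{junc}, we find
$$
\E[F(Y_{t-s})]=\E\big[F(Y_{s,t})+\nabla_wF(Y_{s,t})\cdot A-F(Y_{s,t})M\,\big|\,\Ff_s\big]+O_*(\alpha^2).
$$
Since $\nabla_wF$ is affine, \eqref{crude} and Lemma~\ref{force} allow us to replace the second term by $\int_{s+\tau}^t\nabla_wF(Y_{s,v})\cdot f_v\dd v$, with an error $O_*(\alpha^2)$. By the martingale representation theorem, $F(Y_{s,t})=\E[F(Y_{s,t})|\Ff_s]+\int_s^tH_v\cdot\dd W_v$. We may thus replace $F(Y_{s,t})M$ by $\int_{s+\tau}^tH_v\cdot f_v\dd v$. In the statement, the integral over $[s,s+\tau]$ is negligible. Setting
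$$
\Theta_v:=H_v-(\rho\nabla_xF+\nabla_wF)(Y_{s,v}),
$$
we are reduced to proving that
\begin{equation}\label{goal}
\Big\|\E\Big[\int_{s+\tau}^t\Theta_v\cdot f_v\dd v\,\Big|\,\Ff_s\Big]\Big\|_p\preceq\alpha^2+\delta\Delta_{4p}.
\end{equation}

{\it Step 2.} For $I=[v,v']\subset[s,t]$ with $|I|\geq\delta^N$, let $\Theta_I:=\E[\int_I\Theta_r\dd r|\Ff_v]$. We show that
\begin{equation}\label{ThI}
\|\Theta_I\|_{2p}\preceq\Delta_{4p}|I|^{1/2}+\alpha|I|.
\end{equation}
Let $W_I:=W_{v'}-W_v$, so that $\E[\int_IH_r\dd r|\Ff_v]=\E[F(Y_{s,t})W_I|\Ff_v]$. If $Q$ is the quadratic part of $F$, then
$$
F(Y_{s,t})=F(Y_{s,v'})+\nabla F(Y_{s,v'})\cdot Y_{v',t}+Q(Y_{v',t}).
$$
We condition on $\Ff_{v'}$ and note that the constant $\E[Q(Y_{t-v'})]$ does not contribute, because $\E[W_I|\Ff_v]=0$. By the H\"older inequality, replacing $F(Y_{s,t})$ by $F(Y_{s,v'})$ thus costs at most $C_p\Delta_{4p}|I|^{1/2}$ in $L^{2p}$. Next, by \eqref{J1}, \eqref{J2} and the vanishing of odd moments,
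\begin{align*}
\E[F(Y_{s,v'})W_I|\Ff_v]&=\E\big[\big(\nabla F(Y_{s,v})\cdot Y_{v,v'}+Q(Y_{v,v'})\big)W_I\,\big|\,\Ff_v\big]\\
&=|I|(\rho\nabla_xF+\nabla_wF)(Y_{s,v})+O_*(\alpha|I|).
\end{align*}
Finally, $\E[\int_I\nabla F(Y_{s,r})\dd r|\Ff_v]=|I|\nabla F(Y_{s,v})+O_*(\alpha|I|)$ by \eqref{crude}. This proves \eqref{ThI}.

\medskip

{\it Step 3.} We conclude by a dyadic refinement, in the spirit of sewing lemmas, see e.g. L\^e \cite{Le}. The interval $[s+\tau,t]$ is the union of $m\preceq1$ intervals of the form $J=[s+d,s+2d]$, and it suffices to treat one of them. We cut $J$ into $2^k$ equal intervals and let $f^{(k)}$ be equal, on each of them, to the value of $f$ at its left endpoint. We also set $f^{(-1)}=0$. On an interval $I$ of generation $k\geq0$, the difference $f^{(k)}-f^{(k-1)}$ is a constant vector $e_I$, which is measurable at the left endpoint of $I$. By Lemma~\ref{force}, as long as $|I|\geq\delta^N$,
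$$
\|e_I\|_{2p}\preceq\min\{\alpha d^{-1/2},\,\delta|I|^{1/2}d^{-1}\}.
$$
Generation $k$ contributes $\sum_I\E[\Theta_I\cdot e_I|\Ff_s]$ to \eqref{goal}. By \eqref{ThI}, the $L^p$-norm of this sum is
$$
\preceq\frac d{|I|}\Big(\Delta_{4p}|I|^{1/2}\,\frac{\delta|I|^{1/2}}d+\alpha|I|\,\frac\alpha{\sqrt d}\Big)\leq\delta\Delta_{4p}+\alpha^2.
$$
We stop at the last generation $k$ for which $|I|\geq\delta^N$, so that $k\preceq1$. By \eqref{kernel}, \eqref{rel} and \eqref{mom}, $\|f_v-f^{(k)}_v\|_{2p}\leq C_p\tau^{-3/2}\delta^{N/4-1}$ on $J$. By the Burkholder-Davis-Gundy inequality, $\|(\int_s^t|\Theta_v|^2\dd v)^{1/2}\|_{2p}\leq C_p$. The contribution of $f-f^{(k)}$ is thus negligible if $N$ is large enough, and \eqref{goal} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rec}]
{\it Step 1.} We first improve \eqref{crude} to
\begin{equation}\label{better}
\Delta_p\preceq\sqrt{\alpha\beta}.
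\end{equation}
If $D\leq1$, then $\alpha\leq2\beta$ and there is nothing to do. Let $D>1$, let $F$ be a monomial of degree $1$ or $2$, and let $h=v-s\geq\delta^6$. We apply Lemma~\ref{llt} on $[s,v]$, with $u=v-r$ and $z=X_s-X_r$, and integrate in $r\in[0,s]$. By \eqref{gauss}, $|\bar\Psi|\leq C|\e|(Dh)^{-3/2}\leq C\beta h^{-3/2}$. We find that
$$
\E\big[\nabla_xF(Y_{s,v})\cdot f^s_v\,\big|\,\Ff_s\big]=O_*(\beta h^{-3/2}).
$$
By Lemma~\ref{force}, this quantity is also $O_*(\alpha h^{-1/2})$, so it is $O_*(\sqrt{\alpha\beta}/h)$. Its integral over $h\leq\delta^6$ has $L^p$-norm at most $C_p\delta^3\leq C_p\beta$. Lemma~\ref{dynkin} and \eqref{crude} now give $\Delta_p\preceq\sqrt{\alpha\beta}+\alpha\delta$, which implies \eqref{better} by \eqref{rel}.

\medskip

Since $\delta\sqrt{\alpha\beta}=\beta\delta(1+D)^{1/4}\leq\beta\delta^{1/2}$, the error in Lemma~\ref{dynkin} is in fact $\preceq\beta\delta^{1/2}$.

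\medskip

{\it Step 2.} Let $Q(y)=|y^x|^2$ or $Q(y)=y^x\cdot y^w$. The polynomial $F(y)=Q(Y_1+y)$ has $\Ff_1$-measurable coefficients with bounded moments. We apply Lemma~\ref{dynkin} on $[1,2]$ to each of its monomials and take expectations:
$$
\E[Q(Y_2)]=2\E[Q(Y_1)]+\rho\int_1^2\int_0^1\E\big[\nabla_xQ(Y_t)\cdot\e\nabla g_{\kappa+t-r}(X_t-X_r)\big]\dd r\dd t+O_*(\beta\delta^{1/2}).
$$
We freeze $r$, write $\nabla_xQ(Y_t)=\nabla_xQ(Y_r)+\nabla_xQ(Y_{r,t})$, and apply Lemma~\ref{llt} on $[r,t]$ with $z=0$ and $u=h=t-r$. The errors add up to $O_*(\beta\delta^{1/4})$, because $\int_1^2\int_0^1(t-r)^{-3/2}\dd r\dd t<\infty$. The region $t-r\leq\delta^8$, where we do not use the lemma, contributes $O(\delta^4)$ both to the above integral and to $\gamma$. In \eqref{gauss}, we have $\nabla g_v(0)=0$ and $\nabla^2g_v(0)=-(2\pi v^2)^{-1}I_2$. Summing over the two coordinates, we see that up to $O_*(\beta\delta^{1/4})$, the double integral equals $-4\gamma$ for the first choice of $Q$ and $-2\rho\gamma$ for the second one. Dividing by $4$,
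$$
\frac{D(2)}D=1-\rho\gamma+O(\beta\delta^{1/5}),\qquad\rho(2)\sqrt{\frac{D(2)}D}=\rho\Big(1-\frac{\rho\gamma}2\Big)+O(\beta\delta^{1/5}).
$$
As $|\gamma|\leq\beta$, the terms of first order in $\gamma$ cancel in $\rho(2)$, and the proof is complete.
\end{proof}

\section{Convergence}\label{sec:conv}

By scaling, we may assume that $\kappa=1$. For each $T>0$, the results of Section~\ref{sec:main} apply to $(X_{Tt}/\sqrt T,W_{Tt}/\sqrt T)_{t\geq0}$, which solves \eqref{X} with $\kappa=1/T$. We denote by $\delta(T)$ and $\beta(T)$ the values of $\delta$ and $\beta$ computed with $D=D(T)$.

\begin{lemma}\label{inv}
Consider any sequence of parameters $(\e,\theta,T)$ along which $\delta(T)\to0$. Then $D(Tt)/D(T)\to1$ locally uniformly in $t\in(0,\infty)$, and $(X_{Tt}/\ell_T)_{t\geq0}$ converges in law to a standard Brownian motion.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{J2} for $t\leq2$, and by iteration for larger $t$. It then suffices to prove the convergence on $[0,1]$. Tightness follows from the first bound of \eqref{mom} with $p=8$ and the Kolmogorov criterion. By Lemma~\ref{junction}, for fixed $s<t$ and $\xi\in\R^2$, the difference between $\E[e^{i\xi\cdot Y^x_{s,t}}|\Ff_s]$ and a deterministic number tends to $0$ in $L^1$. Any limit point is thus a continuous process with independent increments, hence a Gaussian process. By \eqref{J2} and \eqref{mom}, it is centered with covariance $tI_2$ at time $t$.
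\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{cross}]
For $j\geq0$, let $D_j,\rho_j,\delta_j,\beta_j$ be the values of $D,\rho,\delta,\beta$ at $T=2^j$. By Proposition~\ref{rec},
\begin{equation}\label{flow}
\frac{D_{j+1}}{D_j}=1-{\rm sgn}(\e)\rho_j\nu_j\beta_j+O(\beta_j\delta_j^{1/5}),\qquad\rho_{j+1}=\rho_j+O(\beta_j\delta_j^{1/5}),
\end{equation}
where
$$
\nu_j:=\frac1{2\pi}\int_1^2\int_0^1\frac{t-r}{(2^{-j}(1+D_j)^{-1}+t-r)^2}\dd r\dd t.
$$
We have $c\leq\nu_j\leq\frac{\log2}\pi$, and $\nu_j\to\frac{\log2}\pi$ as $j\to\infty$, uniformly in the parameters. Since $|\theta^{-1/2}X_1-W_1|\leq|\e|$, the initial values are $D_0=\theta(1+O(|\e|))$ and $\rho_0=1+O(|\e|)$.

\medskip

{\it Step 1.} We show that the errors are summable. Assume that $\rho_j\geq\frac12$ for all $j\leq k$. By \eqref{flow}, for these $j$, the number $\log(D_{j+1}/D_j)$ has the sign of $-\e$, and its absolute value lies between $c\beta_j$ and $C\beta_j$. Consequently,
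$$
\sum_{j\leq k}\beta_j\delta_j^{1/5}\leq C\sum_{j\leq k}\delta_j^{1/5}\Big|\log\frac{D_{j+1}}{D_j}\Big|\leq C\int_0^\infty\Big(\frac{|\e|\sqrt x}{1+x}\Big)^{1/5}\frac{\dd x}x\leq C|\e|^{1/5}.
$$
Hence $\rho_{k+1}\geq1-C|\e|^{1/5}\geq\frac12$. By induction this holds for all $k$, and $\rho_j$ converges to some $\varrho\in[1-C|\e|^{1/5},1]$. The sequence $D_j$ is monotone. It has no limit in $(0,\infty)$, since $\beta_j$ would then be bounded from below. Thus $D_j\to0$ if $\e>0$ and $D_j\to\infty$ if $\e<0$. In both cases $\delta_j\to0$.

\medskip

{\it Step 2.} Let $G(x):=\int_x^\theta(1+y)^2y^{-3/2}\dd y$, which is a decreasing bijection from $(0,\infty)$ onto $\R$. Since $-D_jG'(D_j)\beta_j=|\e|$, we deduce from \eqref{flow} that
\begin{equation}\label{G}
G(D_{j+1})-G(D_j)=\e\big(\rho_j\nu_j+O(\delta_j^{1/5})\big).
\end{equation}

{\it Step 3.} We prove Theorem~\ref{main}. By Step 1 and \eqref{G}, $G(D_j)\sim\pi^{-1}\e\varrho\log(2^j)$. We have $G(x)\sim2x^{-1/2}$ as $x\to0$ and $G(x)\sim-\frac23x^{3/2}$ as $x\to\infty$. Using the first claim of Lemma~\ref{inv} between consecutive dyadic times, we find that as $t\to\infty$,
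$$
\sqrt{D(t)}\sim\frac{2\pi}{\e\varrho\log t}\quad\hbox{if }\e>0,\qquad\sqrt{D(t)}\sim\Big(\frac{3|\e|\varrho\log t}{2\pi}\Big)^{1/3}\quad\hbox{if }\e<0.
$$
Since $\e=\chi\sqrt\theta/4$, this means that $D(t)\sim\theta\sigma(t)^2$. Point (i) follows because $\E[|Z_t|^2]=4tD(t)/\theta$. Point (ii) follows from Lemma~\ref{inv}, because $\delta(T)\to0$.

\medskip

{\it Step 4.} We prove Theorem~\ref{cross}. Here $\delta(t)\leq|\e|\to0$ and $\rho_j\to1$, uniformly in $t$ and $j$. Moreover, $G(D_0)\to0$. We sum \eqref{G} over $j<\lfloor\log_2T\rfloor$ and use Lemma~\ref{inv} to get $G(D(T))\to\sqrt\theta\mu/(4\pi)$. As
$$
G(\theta\sigma^2)=\frac2{\sqrt\theta}\int_\sigma^1\frac{(1+\theta y^2)^2}{y^2}\dd y,
$$
this means that $D(T)\to\theta\sigma_\mu^2$. We conclude by Lemma~\ref{inv}.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{coupling}}\label{app}

Set $a:=\min\{\kappa,\tau\}$. We build $X$ and $X'$ independently on $[0,\tau]$. Afterwards both have the drift functional $b$, and we make successive attempts to give them the same increments forever.

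\medskip

{\it Step 1.} We describe an attempt starting at time $z\geq\tau$, both paths being built on $[0,z]$. Consider the blocks $I_i:=[z+(2^i-1)a,z+(2^{i+1}-1)a]$, $i\geq0$, of length $2^ia$. Assume that the increments of the two paths have coincided on $I_0,\dots,I_{i-1}$. Evaluated on the same increments over $I_i$, the two values of $b_t$ differ only through the paths on $[0,z]$. Since $\kappa+t-z\geq2^ia$ for $t\in I_i$, they differ by at most
$$
\frac{|\e|}5\int_0^z(\kappa+t-r)^{-3/2}\dd r\leq\frac{|\e|}{\sqrt{2^ia}}\min\Big\{1,\frac z{2^ia}\Big\}.
$$
By the Girsanov theorem and the Pinsker inequality, the total variation distance between the two conditional laws of the increments over $I_i$ is at most $q_i:=|\e|\min\{1,z/(2^ia)\}$. Using a maximal coupling and some extra randomness, we extend both paths to $I_i$ so that their increments coincide outside an event of conditional probability exactly $q_i$. On that event we say that the attempt fails, and we start a new one at the end $z':=z+(2^{i+1}-1)a$ of the block. If the attempt never fails, we set $\zeta:=z$. Each path is always extended according to its own conditional law, so the marginals are $\P^f$ and $\P^0$.

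\medskip

{\it Step 2.} Let $j\geq0$ be such that $z\leq2^ja<2z$. Then $q_i=|\e|$ for $i<j$, and $q_i\leq|\e|2^{j-i}$ for $i\geq j$. The attempt thus succeeds with a probability $\pi_z\geq(1-|\e|)^j(1-2|\e|)$.

\medskip

For $i<j$, it fails on $I_i$ with probability $|\e|(1-|\e|)^i$, and then $\sqrt{z'}-\sqrt z\leq2^{i-j+1}\sqrt z$. For $i\geq j$, it fails on $I_i$ with probability at most $|\e|(1-|\e|)^j2^{j-i}$, and then $\sqrt{z'}-\sqrt z\leq2^{1+(i-j)/2}\sqrt z$. Summing over $i$,
$$
\E\big[(\sqrt{z'}-\sqrt z){\bf1}_{\{\rm failure\}}\big]\leq2|\e|(1-|\e|)^j\sqrt z\Big(\sum_{k\geq1}\frac1{(2-2|\e|)^k}+\sum_{k\geq0}2^{-k/2}\Big)\leq\frac12\pi_z\sqrt z
$$
if $|\e|$ is small enough. In other words,
$$
\E\big[\sqrt{z'}\,{\bf1}_{\{\rm failure\}}\big]+\frac12\pi_z\sqrt z\leq\sqrt z.
$$

{\it Step 3.} Let $z_0=\tau,z_1,z_2,\dots$ be the starting times of the attempts. Set $V_n:=\sqrt{z_n}$ if the first $n$ attempts fail, and $V_n:=\frac12\sqrt\zeta$ otherwise. By Step 2, $\E[V_{n+1}]\leq\E[V_n]\leq\sqrt\tau$. Since $z_n\geq na$, some attempt succeeds a.s., and the Fatou lemma gives $\E[\sqrt\zeta]\leq2\sqrt\tau$. \hfill$\square$

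\small
\begin{thebibliography}{99}

\bibitem{ABK} S. Armstrong, A. Bou-Rabee and T. Kuusi. Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. arXiv:2404.01115.

\bibitem{BCJO} N. Berger, D. Conache, A. Johansson and A. \"Oberg. Doeblin measures: uniqueness and mixing properties. arXiv:2303.13891.

\bibitem{CG} G. Cannizzaro and H. Giles. An invariance principle for the 2d weakly self-repelling Brownian polymer. \textit{Probab. Theory Related Fields}.

\bibitem{CMT} G. Cannizzaro, Q. Moulard and F. Toninelli. Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension. arXiv:2501.00344.

\bibitem{CL} M. Cranston and Y. Le Jan. Self attracting diffusions: two case studies. \textit{Math. Ann.} 303 (1995).

\bibitem{DR} R. T. Durrett and L. C. G. Rogers. Asymptotic behavior of Brownian polymers. \textit{Probab. Theory Related Fields} 92 (1992).

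\bibitem{FT} N. Fournier and M. Toma\v sevi\'c. Particle approximation of the doubly parabolic Keller-Segel equation in the plane. \textit{J. Funct. Anal.} 285 (2023).

\bibitem{G} R. Grima. Strong-coupling dynamics of a multicellular chemotactic system. \textit{Phys. Rev. Lett.} 95 (2005), 128103.

\bibitem{JOP} A. Johansson, A. \"Oberg and M. Pollicott. Unique Bernoulli $g$-measures. \textit{J. Eur. Math. Soc.} 14 (2012). arXiv:1004.0650.

\bibitem{Le} K. L\^e. A stochastic sewing lemma and applications. \textit{Electron. J. Probab.} 25 (2020).

\bibitem{RG} J. Romano and A. Gambassi. Anomalous diffusion and run-and-tumble motion of a chemotactic particle in low dimensions. arXiv:2508.20756.

\bibitem{STL} A. Sengupta, S. van Teeffelen and H. L\"owen. Dynamics of a microorganism moving by chemotaxis in its own secretion. \textit{Phys. Rev. E} 80 (2009), 031122. arXiv:0905.1316.

\bibitem{TV} B. T\'oth and B. Valk\'o. Superdiffusive bounds on self-repellent Brownian polymers and diffusion in the curl of the Gaussian free field in $d=2$. \textit{J. Stat. Phys.} 147 (2012).

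\bibitem{TdG} Y. Tsori and P.-G. de Gennes. Self-trapping of a single bacterium in its own chemoattractant. \textit{Europhys. Lett.} 66 (2004), 599. arXiv:q-bio/0405005.

\end{thebibliography}

\end{document}
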